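\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Ground states of the gravitational Vlasov--Poisson system]{On the ground state property of spherical equilibria of the gravitational Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a spherical equilibrium of a self-gravitating collisionless gas whose distribution function decreases with the particle energy. If it is compactly supported and regular enough, it is known to minimize the energy locally among its rearrangements. We prove that it is the global minimizer, unique up to translation, with no assumption on its support, boundedness, regularity or total mass. Consequently, every nontrivial rearrangement class in $L^{9/7}$ contains exactly one such equilibrium, and this equilibrium is orbitally stable under general perturbations. The Hernquist, Jaffe and Navarro--Frenk--White models are covered. For anisotropic equilibria, we obtain global minimality and stability within spherical symmetry.
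\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Galaxies and dark matter halos are modelled as collisionless gases held together by their own gravity. A basic problem of stellar dynamics is to decide which equilibria of such a gas survive small perturbations. The classical answer, going back to Antonov \cite{An}, is that a spherical equilibrium should be stable when its distribution function is a decreasing function of the particle energy. This is the kinetic counterpart of Arnold's second stability theorem for planar ideal fluids, since in both settings the interaction energy works against the Casimir invariants. Our purpose is to identify these equilibria as the states of least energy allowed by the conservation of phase volume.

\subsection{The Vlasov--Poisson system}
The distribution function $f(t,x,v)\ge0$, with $x,v\in\R^3$, satisfies
\begin{equation}\label{vp}
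\partial_tf+v\cdot\nabla_xf-\nabla\phi_f\cdot\nabla_vf=0,\qquad
\phi_f=-|x|^{-1}*\rho_f,\qquad \rho_f=\int f\,dv .
\end{equation}
Nonnegative data in $C^1_c(\R^6)$ generate global classical solutions \cite{Pf,LP}. These conserve the \emph{energy} $H=K-W$, where
\[
K(f)=\frac12\iint|v|^2f\,dxdv,\qquad
W(f)=\frac12\iint\frac{\rho_f(x)\rho_f(y)}{|x-y|}\,dxdy .
\]
They also conserve the function $\mu_f(s):=|\{f>s\}|$, $s>0$. In other words, they stay in one \emph{rearrangement class}
\[
\mathcal R_f:=\{g\ge0\mid \mu_g=\mu_f\}.
\]

\emph{We set $q=9/7$ once and for all}, and work in the energy space
\[
\X:=\{f\in L^q(\R^6)\mid f\ge0,\ K(f)<\infty\},\qquad \|f\|_\X:=\|f\|_q+K(|f|).
\]
Splitting the integral over $v$ at $|v|=R$, optimizing in $R$ and using H\"older's inequality gives $\|\rho_f\|_{6/5}\le C\|f\|_q^{3/4}K(f)^{1/4}$. By the Hardy--Littlewood--Sobolev inequality, $\phi_f\in L^6$, the energy is continuous on $\X$, and
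\begin{equation}\label{Wlip}
0\le W(f)-W(g)\le C\|f-g\|_q^{3/4}\|f\|_q^{3/4}K(f)^{1/2}\qquad\text{if }0\le g\le f.
\end{equation}
Taking $g=0$, we see that $K$ is bounded on any set on which $\|f\|_q$ and $H$ are bounded above. Translations are denoted by $\tau_af(x,v):=f(x-a,v)$.

\subsection{Antonov's stability criterion}

\begin{definition}\label{defiso}
A nonzero $Q\in\X$ is an \emph{isotropic equilibrium} if $\phi_Q$ is radial and
\[
Q=F\Big(\frac{|v|^2}2+\phi_Q(x)\Big)\quad\text{a.e.}
\]
for some nonincreasing function $F:\R\to[0,\infty]$.
\end{definition}

The most general nonlinear result that we know for these states is the following.

\begin{theorem}[Lemou--M\'ehats--Rapha\"el, \cite{LMR12}]\label{lmr}
Let $Q$ be a continuous, compactly supported isotropic equilibrium. Suppose that, for some $e_0<0$, the function $F$ is continuous, vanishes on $[e_0,\infty)$, and is $C^1$ with $F'<0$ on $(-\infty,e_0)$. Then, modulo translations, $Q$ is a strict local minimizer of $H$ in $\mathcal R_Q$ and is stable.
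\end{theorem}

The main steps in the development of the subject were these.
\begin{itemize}
\item Linear stability was established by Antonov \cite{An} and by Doremus, Feix and Baumann \cite{DFB}.
\item Wiechen, Ziegler and Schindler \cite{WZS} and Aly \cite{Aly} studied the state of lowest energy under the phase volume constraints, and showed that it is isotropic and spherical.
\item Wolansky \cite{Wo} and Guo and Rein \cite{GR01} proved nonlinear stability for minimizers of energy-Casimir functionals. Only some equilibria arise in this way, and such minimizers need not be unique \cite{Sc}.
\item The King model was treated under spherical perturbations in \cite{GR07,GL}. Regular, compactly supported anisotropic models were treated under such perturbations in \cite{LMR11}.
\item Theorem \ref{lmr} followed in 2012, and Lemou \cite{Le} gave a quantitative version. Both rest on the coercivity of a second variation at $Q$, so they are local in nature.
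\end{itemize}
To our knowledge, two questions have remained open.
\begin{itemize}
\item[(Q1)] Is the state of lowest energy in a rearrangement class unique, and is every isotropic equilibrium such a state?
\item[(Q2)] Does nonlinear stability hold for equilibria with a central cusp, infinite extent or infinite mass?
\end{itemize}
Question (Q2) concerns the standard models of elliptical galaxies and dark halos \cite{BT}; see Example \ref{ex}.

\subsection{Main results}
Both questions have a positive answer. The first two theorems settle (Q1).

\begin{theorem}[Ground state property]\label{thm1}
Let $Q$ be an isotropic equilibrium. Then
\[
H(f)\ge H(Q)\qquad\forall\,f\in\X\cap\mathcal R_Q,
\]
with equality if and only if $f=\tau_aQ$ for some $a\in\R^3$.
\end{theorem}

\begin{theorem}[Existence and rigidity]\label{thm2}
For every nonnegative, nonzero $f_*\in L^q(\R^6)$, the class $\mathcal R_{f_*}$ contains exactly one isotropic equilibrium.
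\end{theorem}

Call a map $f:\R\to\X$ \emph{admissible} if $f(t)\in\mathcal R_{f(0)}$ and $H(f(t))\le H(f(0))$ for all $t$. Classical solutions are admissible. So is any weak solution that preserves $\mu_f$ and does not gain energy.

\begin{theorem}[Orbital stability]\label{thm3}
Let $Q$ be an isotropic equilibrium. Given $\varepsilon>0$, there is $\delta>0$ such that every admissible map with
\begin{equation}\label{close}
\|f(0)-Q\|_q<\delta,\qquad H(f(0))<H(Q)+\delta
\end{equation}
satisfies
\[
\inf_{a\in\R^3}\|\tau_af(t)-Q\|_\X<\varepsilon\qquad\forall\,t\in\R .
\]
If $Q\in L^1$, the same holds with the $L^1$ norm added to the norms in the hypothesis and in the conclusion.
\end{theorem}

\begin{remark}
No symmetry is imposed on the perturbation. Condition \eqref{close} holds whenever $\|f(0)-Q\|_\X$ is small. Smooth, compactly supported functions are dense in $\X$, so every neighborhood of $Q$ contains data of global classical solutions, even when $Q$ is unbounded or has infinite mass. We make no claim about the Cauchy problem for rough data.
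\end{remark}

\begin{example}\label{ex}
With $r=|x|$, consider the models of Hernquist \cite{He}, Jaffe \cite{Ja} and Navarro, Frenk and White \cite{NFW}:
\[
4\pi\rho=\frac{2}{r(1+r)^3},\qquad 4\pi\rho=\frac1{r^2(1+r)^2},\qquad 4\pi\rho=\frac1{r(1+r)^2}.
\]
All three are unbounded and have infinite extent, and the last has infinite mass. Theorem \ref{lmr} applies to none of them. We check in Section \ref{secex} that each is the density of an isotropic equilibrium, so Theorem \ref{thm3} applies to all of them.
\end{example}

For spherically symmetric solutions, the angular momentum $\ell=|x\times v|$ of each particle is conserved as well. Put $u=x\cdot v/r$. Then $dxdv=8\pi^2\ell\,dr\,du\,d\ell$, and the conserved distribution function can be refined to
\[
\mu_f(s,\ell):=|\{(r,u)\mid f(r,u,\ell)>s\}|.
\]

\begin{theorem}[Anisotropic equilibria]\label{thm4}
Let $Q\in\X$ be nonzero and spherically symmetric. Suppose that $Q=F(|v|^2/2+\phi_Q,\ell)$, where $F$ is measurable and nonincreasing in its first argument.
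\begin{itemize}
\item[(i)] If $f\in\X$ is spherically symmetric, $f\ne Q$, and $\mu_f(s,\ell)=\mu_Q(s,\ell)$ a.e., then $H(f)>H(Q)$. In particular, such an equilibrium is determined by the function $\mu_Q(s,\ell)$.
\item[(ii)] Given $\varepsilon>0$, there is $\delta>0$ such that every spherically symmetric classical solution obeying \eqref{close} satisfies $\|f(t)-Q\|_\X<\varepsilon$ for all $t$.
\end{itemize}
\end{theorem}

Our results parallel the recent work of F.~Wang, G.~Wang and B.~Zuo \cite{WWZ} on Arnold's second theorem. They compare a steady flow with all of its rearrangements at once, by convex duality. A rearrangement does not change the mass, so an additive constant in the stream function drops out of the comparison, and this raises the spectral threshold in Arnold's condition. Uniqueness of the global extremizer then gives rigidity and, through a criterion of Burton type \cite{Bu}, stability.

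We pass from uniqueness to rigidity and stability in the same way. In our setting, a mass constraint holds separately on every layer $\{f>s\}$. Each layer then has its own free constant, the number $e_s$ in \eqref{layer}, and no threshold appears. Global minimality rests on a new observation: \emph{if each layer is moved by its own radial transport map, then the energy lies above its tangent plane in the variable $1/r$.} This is the content of Lemmas \ref{newton} and \ref{key}.

Several other ingredients are borrowed. The reduction to spatial densities is as in \cite{Wo,Re}. The use of transport maps goes back to McCann \cite{Mc}. For a single density, radial transport was used in \cite{CC,CCH} to show that stationary states of Keller--Segel models are global minimizers. Our tightness argument adapts one of Burchard and Guo \cite{BG}.

Section \ref{secrel} introduces a relaxation of the rearrangement class, and Section \ref{secmain} proves Theorems \ref{thm1} and \ref{thm2}. The stability criterion is given in Section \ref{secbur}. It is applied to Theorems \ref{thm3} and \ref{thm4} in Sections \ref{secstab} and \ref{secani}. Section \ref{secex} treats Example \ref{ex}.

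\section{A relaxed class}\label{secrel}

Fix a nonnegative, nonzero $f_*\in L^q$ and put $\mu=\mu_{f_*}$. The nonincreasing rearrangement on $(0,\infty)$ of a function $g$ is written $g^*$. For a measurable $\chi:(0,\infty)\times\R^6\to[0,1]$ and $0<\delta<1$, set
\[
f_\chi:=\int_0^\infty\chi(s,\cdot)\,ds,\qquad f^\delta_\chi:=\int_\delta^{1/\delta}\chi(s,\cdot)\,ds .
\]
We abbreviate $K(\chi)=K(f_\chi)$, and likewise for $W$ and $H$. The density of $f_\chi^\delta$ is written $\rho_\chi^\delta$. Define
\[
\LL:=\Big\{\chi\;\Big|\;\iint\chi(s,x,v)\,dxdv\le\mu(s)\text{ for a.e. }s,\ \ K(\chi)<\infty\Big\}.
\]
If $f\in\X$ and $\mu_f\le\mu$, then $\chi_f:=\one_{\{f>s\}}$ belongs to $\LL$, and $f_{\chi_f}=f$.

\begin{lemma}\label{tails}
If $\iint\chi(s,\cdot)\le\mu(s)$ for a.e. $s$, then $\|f_\chi\|_q\le\|f_*\|_q$. Moreover, $\|f_\chi-f_\chi^\delta\|_q\to0$ as $\delta\to0$, uniformly in such $\chi$.
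\end{lemma}

\begin{proof}
Let $I\subset(0,\infty)$ be measurable and $0\le g\in L^{9/2}$. Since $0\le\chi\le1$,
\[
\iint g\int_I\chi\,ds\,dxdv\le\int_I\int_0^{\mu(s)}g^*(t)\,dtds=\int_0^\infty g^*(t)\,\big|I\cap(0,(f_*)^*(t))\big|\,dt .
\]
The choice $I=(0,\infty)$ gives the first assertion by duality. The complement of $[\delta,1/\delta]$ gives
\[
\|f_\chi-f^\delta_\chi\|_q\le\|\min(f_*,\delta)+(f_*-1/\delta)_+\|_q\to0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{weak}
Let $\chi_n\in\LL$ converge weakly-$*$ in $L^\infty$ to $\chi$, with $K(\chi_n)$ bounded.
\begin{itemize}
\item[(i)] $\chi\in\LL$, $K(\chi)\le\liminf K(\chi_n)$, and $f_{\chi_n}\rightharpoonup f_\chi$ in $L^q$.
\item[(ii)] If, for every small $\delta$, the densities $\rho^\delta_{\chi_n}$ are radial or form a tight sequence in $L^1$, then $W(\chi_n)\to W(\chi)$.
\item[(iii)] If $W(\chi_n)\to W(\chi)$, $H(\chi_n)\to H(\chi)$ and $f_\chi\in\mathcal R_{f_*}$, then $\|f_{\chi_n}-f_\chi\|_\X\to0$.
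\end{itemize}
\end{lemma}

\begin{proof}
For (i), test against bounded, compactly supported functions and use Lemma \ref{tails}.

By \eqref{Wlip} and Lemma \ref{tails}, it is enough to prove (ii) for $f^\delta_{\chi_n}$ with $\delta$ fixed. These functions are bounded by $1/\delta$ and have bounded mass and kinetic energy. Hence $\rho^\delta_{\chi_n}$ is bounded in $L^1\cap L^{5/3}$ and converges weakly in $L^{5/3}$ to $\rho_\chi^\delta$. The potential energy is a multiple of the squared $\dot H^{-1}$ norm of the density, and $L^{5/3}(B_R)$ embeds compactly in $\dot H^{-1}(\R^3)$. So the potential energies of the restrictions to $B_R$ converge. For a radial density $\rho$, the part outside $B_R$ contributes at most $\|\rho\|_1^2/R$, by Newton's theorem. For a tight sequence, that part is uniformly small in $L^1$ when $R$ is large, hence also in $L^{6/5}$. This proves (ii).

In (iii), we have $\|f_{\chi_n}\|_q\le\|f_\chi\|_q$, so the weak convergence in $L^q$ is strong. Since $K(\chi_n)\to K(\chi)$, Scheff\'e's lemma along a.e. convergent subsequences gives $K(|f_{\chi_n}-f_\chi|)\to0$.
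\end{proof}

We next symmetrize layer by layer. For $\chi\in\LL$, let $\sigma_s(x):=\int\chi(s,x,v)\,dv$, and let $\sigma_s^\sharp$ be its symmetric decreasing rearrangement in $\R^3$. Put
\[
\chi^\sharp(s,x,v):=\one_{\{\frac{4\pi}3|v|^3<\sigma_s^\sharp(x)\}},\qquad
U(\sigma):=\frac3{10}\Big(\frac3{4\pi}\Big)^{2/3}\int\sigma^{5/3}dx .
\]
Among functions of $v$ with values in $[0,1]$ and given integral, the indicator of a centered ball is the only one of least second moment. Therefore
\begin{equation}\label{bath}
K(\chi)\ge\int_0^\infty U(\sigma_s)\,ds=K(\chi^\sharp),
\end{equation}
with equality only if $\chi(s,x,\cdot)$ is such an indicator for a.e. $(s,x)$. In particular, $\chi^\sharp\in\LL$.

Set $B_t(\alpha,\beta):=\iint_{|x-y|<t}\alpha(x)\beta(y)\,dxdy$. Since $|x|^{-1}=\int_{|x|}^\infty t^{-2}dt$,
\begin{equation}\label{riesz}
W(\chi^\sharp)-W(\chi)=\frac12\iiint\Big[B_t(\sigma_s^\sharp,\sigma_{s'}^\sharp)-B_t(\sigma_s,\sigma_{s'})\Big]\frac{dt}{t^2}\,ds\,ds' .
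\end{equation}
The integrand is nonnegative by Riesz's inequality \cite[Theorem 3.7]{LL}. We also need the strict form \cite[Theorem 3.9]{LL}: if $\alpha,\beta\ge0$ are nonzero and $\iint\alpha(x)\beta(y)|x-y|^{-1}$ is finite and unchanged by symmetrization, then $\alpha=\alpha^\sharp(\cdot-a)$ and $\beta=\beta^\sharp(\cdot-a)$ with one and the same $a$.

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{secmain}

\subsection{Proof of Theorem \ref{thm1}}
Let $Q$ be an isotropic equilibrium, and take $f_*=Q$. Write $\phi=\phi_Q$ and $m(r)=\int_{B_r}\rho_Q$. Then $\phi'=m/r^2$, and $\phi$ increases to $0$, with $\phi\le-c/r$ for large $r$.

Only levels $s$ with $\mu(s)>0$ play a role. For these, up to a null set,
\begin{equation}\label{layer}
\{Q>s\}=\Big\{\frac{|v|^2}{2}+\phi<e_s\Big\}
\end{equation}
for some number $e_s$. We have $e_s<0$, because $\mu(s)<\infty$ while $\int|\phi|^{3/2}=\infty$. The density and the pressure of this layer are
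\[
\rho_s=\frac{4\pi}3\big(2(e_s-\phi)\big)_+^{3/2},\qquad p_s=\frac{4\pi}{15}\big(2(e_s-\phi)\big)_+^{5/2}.
\]
They are radial, nonincreasing, continuous for $r>0$, and positive exactly on a ball $B_{R_s}$. Moreover,
\begin{equation}\label{hydro}
p_s'=-\frac{\rho_s\,m}{r^2},\qquad U(\rho_s)=\frac32\int p_s\,dx<\infty,\qquad K(Q)=\int_0^\infty U(\rho_s)\,ds .
\end{equation}

The first lemma bounds the potential energy by an expression that is linear in the inverse radii. It also serves for Theorem \ref{thm4}. By the \emph{radial mass distribution} of a radial density $\rho$ we mean the measure $4\pi r^2\rho(r)\,dr$.

\begin{lemma}\label{newton}
Let $Q,f\in\X$ have radial densities, and let $m(r)=\int_{B_r}\rho_Q$. Let $\nu$ be a $\sigma$-finite measure, and let $r$ and $T$ be measurable functions with values in $(0,\infty)$ and $(0,\infty]$, respectively. Suppose that $r$ maps $\nu$ to the radial mass distribution of $\rho_Q$, and that $T$ maps $\nu|_{\{T<\infty\}}$ to that of $\rho_f$. Then
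\[
W(f)\le\int\frac{m(r)}{T}\,d\nu,\qquad W(Q)=\int\frac{m(r)}{r}\,d\nu .
\]
\end{lemma}

\begin{proof}
The set $\{r=r'\}$ is null for $\nu\otimes\nu$. By Newton's theorem and symmetry,
\[
W(f)=\frac12\iint\min\Big(\frac1T,\frac1{T'}\Big)d\nu\,d\nu'
=\iint_{r'<r}\min\Big(\frac1T,\frac1{T'}\Big)d\nu\,d\nu'
\le\iint_{r'<r}\frac{d\nu\,d\nu'}T .
\]
Here primes refer to the second copy of $\nu$. The last integral equals $\int m(r)T^{-1}d\nu$. When $T=r$, the inequality is an equality.
\end{proof}

Now fix $s$ and drop it from the notation $\rho_s,p_s,R_s$. Let $\sigma\in L^{5/3}$ be nonnegative, radial and nonincreasing, with $\int\sigma\le\int\rho$. Choose $r_1\in[0,R]$ with $\int_{B_{r_1}}\rho=\int\sigma$. For $0<r<r_1$, define
\begin{equation}\label{Tj}
\int_{B_{T(r)}}\sigma=\int_{B_r}\rho,\qquad j(r):=\Big(\frac{\sigma(T(r))}{\rho(r)}\Big)^{1/3}.
\end{equation}
For $r\ge r_1$, put $T=\infty$ and $j=0$. Both densities are locally bounded above and below inside their supports, away from the origin. So $T$ is locally bi-Lipschitz on $(0,r_1)$, with $T(0+)=0$, and
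\begin{equation}\label{jac}
T^2T'=r^2j^{-3}\qquad\text{a.e. in }(0,r_1).
\end{equation}

\begin{lemma}\label{key}
We have
\[
U(\sigma)=\frac32\int p\,j^2\,dx,\qquad \int\frac{\rho\,m}{T}\,dx\le3\int p\,j\,dx .
\]
If $\sigma=\rho$, then $T=r$ and $j=1$ on $B_R$, and the inequality is an equality.
\end{lemma}

\begin{proof}
The identity follows from $\int\sigma^{5/3}=\int\sigma(T)^{2/3}\rho=\int\rho^{5/3}j^2$.

For the inequality, let $w=r/T$ on $(0,r_1)$. Then $w-rw'=r^2T'/T^2>0$, and \eqref{jac} gives
\[
j^3\,(w-rw')=w^4 .
\]
By the inequality between the arithmetic and geometric means, $4w\le3j+(w-rw')$. That is,
\begin{equation}\label{amgm}
3j\ge r^{-2}(r^3w)' .
\end{equation}
Multiply by $pr^2$, integrate over $[a,b]\subset(0,r_1)$ and use \eqref{hydro}:
\begin{equation}\label{parts}
3\int_a^bp\,j\,r^2dr\ge\Big[\frac{p\,r^4}{T}\Big]_a^b+\int_a^b\frac{\rho\,m}{T}\,r^2dr .
\end{equation}
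The boundary term at $b$ is nonnegative. For the one at $a$, H\"older's inequality gives
\[
\frac{4\pi}3\rho(a)a^3\le\int_{B_{T(a)}}\sigma\le C\|\sigma\|_{5/3}\,T(a)^{6/5}.
\]
Hence
\[
\frac{p(a)a^4}{T(a)}\le C_\sigma\big(\rho(a)^{5/3}a^3\big)^{1/2}.
\]
This tends to $0$ as $a\to0$, since $\rho$ is nonincreasing and belongs to $L^{5/3}$. Letting $a\to0$ and $b\to r_1$ proves the inequality.

If $\sigma=\rho$, then \eqref{amgm} is an equality, and the boundary term at $b$ tends to $0$ because $p(R)=0$.
\end{proof}

Theorem \ref{thm1} is the case $\chi=\chi_f$ of the next proposition. We write $T_s,j_s$ for the functions \eqref{Tj} associated with $\rho_s$ and $\sigma_s^\sharp$.

\begin{proposition}\label{main}
For every $\chi\in\LL$,
\begin{equation}\label{deficit}
H(\chi)-H(Q)\ge\big[K(\chi)-K(\chi^\sharp)\big]+\big[W(\chi^\sharp)-W(\chi)\big]+\frac32\iint p_s\,(j_s-1)^2dx\,ds ,
\end{equation}
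and the three terms on the right are nonnegative. If $H(\chi)=H(Q)$, then $\chi=\chi_{\tau_aQ}$ for some $a$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{newton} with $d\nu=\rho_s(x)\,dxds$, $r=|x|$ and $T=T_s(|x|)$. Together with Lemma \ref{key}, it yields
\[
H(\chi^\sharp)\ge\frac32\iint p_s\,(j_s^2-2j_s)\,dxds=-K(Q)+\frac32\iint p_s\,(j_s-1)^2dxds .
\]
The equality statements of the two lemmas give $W(Q)=2K(Q)$, so $H(Q)=-K(Q)$. This proves \eqref{deficit}. The signs follow from \eqref{bath} and \eqref{riesz}.

Suppose that $H(\chi)=H(Q)$, so that all three terms vanish. For a.e. $s$ we have $j_s=1$ a.e. in $B_{R_s}$. By \eqref{jac}, $T_s=r$, so $\sigma_s^\sharp=\rho_s$. By the strict Riesz inequality, for a.e. pair $(s,s')$, the functions $\sigma_s$ and $\sigma_{s'}$ are translates of $\rho_s$ and $\rho_{s'}$ by a common vector. This vector is the center of mass of each of them, so it equals a fixed $a$ for a.e. $s$. Equality in \eqref{bath} now gives $\chi=\chi_{\tau_aQ}$.
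\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
By Theorem \ref{thm1}, two isotropic equilibria in one class have the same energy, and so are translates of each other. Both densities are radial and nonincreasing about the origin, so the two equilibria coincide.

For existence, we minimize $H$ over $\LL$. The infimum is finite by \eqref{Wlip} and Lemma \ref{tails}. It is negative, because $\chi(s,x/\lambda,\lambda v)$ belongs to $\LL$ and has energy $\lambda^{-2}K(\chi)-\lambda^{-1}W(\chi)$. By \eqref{bath} and \eqref{riesz}, there is a minimizing sequence of symmetrized states. Lemma \ref{weak} then provides a minimizer $\chi$ with nonzero radial density.

Let $\phi$ be the potential of $\chi$, and $e:=|v|^2/2+\phi$. Since $W$ is a nonnegative quadratic form,
\[
H(\tilde\chi)\le\iint e\,f_{\tilde\chi}\,dxdv+W(\chi)\qquad\forall\,\tilde\chi\in\LL,
\]
with equality at $\tilde\chi=\chi$. So $\chi$ minimizes $\iint e\,f_{\tilde\chi}$ over $\LL$.

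Let $A(t):=|\{e<t\}|$ for $t<0$. This function is finite because $\phi\in L^6$. It is continuous and strictly increasing where positive. It tends to $0$ as $t\to-\infty$, and to $\infty$ as $t\uparrow0$ because $\phi\le-c/r$ for large $r$. When $\mu(s)>0$, choose $e_s<0$ with $A(e_s)=\mu(s)$ and put $\tilde\chi(s,\cdot)=\one_{\{e<e_s\}}$. For the other $s$, put $\tilde\chi(s,\cdot)=0$. Then
\[
f_{\tilde\chi}=(f_*)^*(A(e))\,\one_{\{e<0\}}\in\mathcal R_{f_*}.
\]
Since $|v|^2\le2|\phi|$ where $e<0$, H\"older's inequality gives $K(\tilde\chi)\le C\|\phi\|_6^{4/3}\|f_*\|_q$. Thus $\tilde\chi\in\LL$.

For a.e. $s$ with $\mu(s)>0$,
\[
\iint e\,(\chi-\tilde\chi)\,dxdv=\iint|e-e_s|\,|\chi-\tilde\chi|\,dxdv+e_s\Big(\iint\chi\,dxdv-\mu(s)\Big).
\]
Both terms on the right are nonnegative, while the integral in $s$ of the left side is nonpositive. Hence $\chi=\tilde\chi$, and $f_\chi$ is an isotropic equilibrium in $\mathcal R_{f_*}$. \qed

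\section{A Burton-type stability criterion}\label{secbur}

As in \cite{Bu} and \cite[Section 4]{WWZ}, a perturbed state is compared with a ``follower'' that satisfies the constraints of $Q$. The kinetic energy is not continuous in $L^q$, so here the follower has to lie below the perturbed state.

\begin{theorem}\label{burton}
Let $Q\in\X$, $f_*=Q$ and $\mathcal C\subset\LL$. Let $G$ be the group of translations or the trivial group. Assume that
\begin{itemize}
\item[(a)] $H\ge H(Q)$ on $\mathcal C$;
\item[(b)] whenever $\chi_n\in\mathcal C$ and $H(\chi_n)\to H(Q)$, we have $\inf_{\tau\in G}\|\tau f_{\chi_n}-Q\|_\X\to0$ along a subsequence.
\end{itemize}
Given $\varepsilon>0$, there is $\delta>0$ with the following property. If $f,g\in\X$ satisfy
\begin{equation}\label{foll}
H(f)<H(Q)+\delta,\qquad g\le f,\qquad\chi_g\in\mathcal C,\qquad\|f-g\|_q<\delta,
\end{equation}
then $\inf_{\tau\in G}\|\tau f-Q\|_\X<\varepsilon$.
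\end{theorem}

\begin{proof}
Suppose that the conclusion fails for pairs $f_n,g_n$ satisfying \eqref{foll} with $\delta=1/n$. The norms $\|f_n\|_q$ are bounded, so $K(f_n)$ is bounded. By \eqref{Wlip}, $W(f_n)-W(g_n)\to0$. Therefore
\[
H(Q)\le H(g_n)=H(f_n)-K(f_n-g_n)+o(1)\le H(Q)-K(f_n-g_n)+o(1).
\]
It follows that $\|f_n-g_n\|_\X\to0$ and $H(g_n)\to H(Q)$. Applying (b) to $\chi_{g_n}$ gives a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{secstab}

We apply Theorem \ref{burton} with $\mathcal C=\LL$ and the group of translations. Proposition \ref{main} gives (a), and the next proposition gives (b).

\begin{proposition}\label{compact}
Let $Q$ be an isotropic equilibrium. If $\chi_n\in\LL$ and $H(\chi_n)\to H(Q)$, then, along a subsequence, suitable translates of $f_{\chi_n}$ converge to $Q$ in $\X$.
\end{proposition}

\begin{proof}
The three terms in \eqref{deficit} tend to $0$. Passing to a subsequence, we may assume that, for a.e. $s$, $j_{n,s}\to1$ a.e. in $(0,R_s)$.

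\emph{Step 1: for these $s$, $\sigma^\sharp_{n,s}\to\rho_s$ in $L^1$.} Drop the index $s$. Take $r\in(0,R)$ with $j_n(r)\to1$, so that $T_n(r)<\infty$ for large $n$. Since $\sigma_n^\sharp$ is nonincreasing,
\[
j_n(t)^{-3}\le\frac{\rho(t)}{\rho(r)\,j_n(r)^3}\qquad\text{for }0<t<r .
\]
By \eqref{jac} and dominated convergence,
\[
T_n(r)^3=3\int_0^rj_n(t)^{-3}t^2dt\to r^3 .
\]
So $T_n(r)\to r$ and $\sigma_n^\sharp(T_n(r))\to\rho(r)$ for a.e. $r<R$. As $\sigma_n^\sharp$ is monotone and $\rho$ is continuous, $\sigma_n^\sharp\to\rho$ pointwise on $(0,R)$. Finally, $\int\sigma_n^\sharp\le\int\rho$ gives
\[
\|\sigma_n^\sharp-\rho\|_1\le2\int(\rho-\sigma_n^\sharp)_+\to0 .
\]

\emph{Step 2: tightness.} Fix $\delta_0$ with $\int_{\delta_0}^{1/\delta_0}\mu>0$, and let $\delta\le\delta_0$. Write
\[
\alpha_n=\rho^\delta_{\chi_n},\qquad\beta_n=\rho^\delta_{\chi_n^\sharp},\qquad\beta=\int_\delta^{1/\delta}\rho_s\,ds .
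\]
The function $\beta$ is supported in the ball of radius $R:=R_\delta$. By Step 1 and dominated convergence, $\beta_n\to\beta$ in $L^1$. Hence $\|\alpha_n\|_1=\|\beta_n\|_1\to\|\beta\|_1$, and $B_t(\beta_n,\beta_n)\to\|\beta\|_1^2$ uniformly for $t\ge2R$.

Restrict the integral \eqref{riesz}, whose integrand is nonnegative, to $s,s'\in[\delta,1/\delta]$ and $t\in[2R,3R]$. This gives
\[
\int_{2R}^{3R}\big[B_t(\beta_n,\beta_n)-B_t(\alpha_n,\alpha_n)\big]\frac{dt}{t^2}\to0 .
\]
Since $B_t$ increases with $t$, we deduce that $B_{3R}(\alpha_n,\alpha_n)\to\|\beta\|_1^2$. So there are points $a_n^\delta$ such that the mass of $\alpha_n$ outside the ball of radius $3R_\delta$ about $a_n^\delta$ tends to $0$.

Because $\rho^\delta_{\chi_n}\ge\rho^{\delta_0}_{\chi_n}$, the balls obtained for $\delta$ and for $\delta_0$ intersect when $n$ is large. Translating $\chi_n$ by $-a_n^{\delta_0}$ therefore makes $\rho^\delta_{\chi_n}$ tight for every $\delta\le\delta_0$.

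\emph{Step 3: conclusion.} Let $\chi$ be a weak-$*$ limit of a subsequence of the translated states. By Lemma \ref{weak}(i) and (ii), $\chi\in\LL$, $W(\chi_n)\to W(\chi)$ and $H(\chi)\le H(Q)$. Proposition \ref{main} gives $\chi=\chi_{\tau_aQ}$, and Lemma \ref{weak}(iii) gives convergence in $\X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix $t$ and write $f=f(t)$. Since $\mu_f$ is finite, Ryff's theorem \cite[Chapter 2, Section 7]{BS} provides a measure preserving map $\theta$ from $\{f>0\}$ to $(0,|\{f>0\}|)$ such that $f=f^*\circ\theta$ there. Define
\[
g:=\min(f^*,Q^*)\circ\theta\ \text{ on }\{f>0\},\qquad g:=0\ \text{ elsewhere}.
\]
Then $g\le f$ and $\mu_g\le\mu_Q$. Rearrangement is a contraction in $L^q$, and $f^*=f(0)^*$. So
\[
\|f-g\|_q\le\|f^*-Q^*\|_q\le\|f(0)-Q\|_q<\delta .
\]
Thus \eqref{foll} holds, and Theorem \ref{burton} gives the first assertion.

For the last assertion, note that $\|f(t)\|_1=\|f(0)\|_1$. By Scheff\'e's lemma, nonnegative functions that converge to $Q$ in $L^q$, and whose masses converge to $\|Q\|_1$, also converge in $L^1$.
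\end{proof}

\section{Proof of Theorem \ref{thm4}}\label{secani}

The layers are now labelled by $(s,\ell)$. Take $f_*=Q$. Let $\mathcal C$ be the set of spherically symmetric $\chi\in\LL$ such that
\[
\iint\chi(s,r,u,\ell)\,drdu\le\mu_Q(s,\ell)\qquad\text{for a.e. }(s,\ell).
\]

\begin{proposition}\label{ani}
If $\chi\in\mathcal C$, then $H(\chi)\ge H(Q)$, with equality only for $\chi=\chi_Q$.
\end{proposition}

\begin{proof}
Fix $(s,\ell)$ with $\ell>0$ and $0<\mu_Q(s,\ell)<\infty$, and put $V=\phi_Q+\ell^2/(2r^2)$. The derivative $V'=(rm-\ell^2)/r^3$ vanishes at exactly one point, where it changes sign from negative to positive. Since $m\le Cr^{1/2}$ by H\"older's inequality, $V\to\infty$ as $r\to0$. Also, $V\to0$ at infinity, with $V\le-c/r$ for large $r$.

The layer of $Q$ has finite area, so it is of the form $\{u^2/2+V<e\}$ with $e<0$. Its line density
\[
\rho(r)=2\sqrt{2(e-V(r))_+}
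\]
is positive on an interval $(r_-,r_+)$ with $0<r_-<r_+<\infty$ and $V'(r_-)<0$. The function $p=\rho^3/12$ satisfies $p'=-\rho V'$.

Let $\sigma(r)=\int\chi\,du$. The kinetic energy of the layer of $\chi$ is finite for a.e. $(s,\ell)$, and it is at least
\[
U_\ell(\sigma):=\int_0^\infty\Big(\frac{\sigma^3}{24}+\frac{\ell^2\sigma}{2r^2}\Big)dr .
\]
Equality holds only if $\chi$ is the indicator of a centered interval in $u$ for a.e. $r$.

For $r\in(r_-,r_+)$, define
\[
T(r):=\inf\Big\{t\;\Big|\;\int_0^t\sigma>\int_{r_-}^r\rho\Big\}\in(0,\infty],\qquad w:=\frac rT,\qquad j:=\frac{\sigma(T)}{\rho},
\]
with $w=j=0$ where $T=\infty$. The nondecreasing map $T$ sends $\rho\,dr$, restricted to $\{T<\infty\}$, to $\sigma\,dr$. In particular, preimages of null sets are null, and the chain rule gives $T'=1/j$ a.e. on $\{T<\infty\}$. Moreover,
\begin{equation}\label{Ul}
U_\ell(\sigma)=\frac12\int\Big(p\,j^2+\frac{\rho\,\ell^2w^2}{r^2}\Big)dr .
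\end{equation}

The function $rw=r^2/T$ has locally bounded variation. The singular part of its derivative is nonpositive, and its a.e. derivative on $\{T<\infty\}$ is $2w-w^2/j\le j$. So $(rw)'\le j$ in the sense of measures. We multiply by $p$ and integrate by parts. The boundary term at $r_+$ vanishes. Near $r_-$, unless $\sigma=0$,
\[
c\,(r-r_-)^{3/2}\le\int_0^{T(r)}\sigma\le T(r)^2\int_0^\infty\frac{\sigma(t)}{t^2}\,dt,\qquad p(r)\le C(r-r_-)^{3/2}.
\]
Hence the boundary term $pr^2/T$ vanishes at $r_-$ too. Since $V'rw=m/T-\ell^2w/r^2$, we obtain
\begin{equation}\label{lin}
\int\frac{\rho\,m}{T}\,dr\le\int\Big(p\,j+\frac{\rho\,\ell^2w}{r^2}\Big)dr ,
\end{equation}
with equality when $\sigma=\rho$.

Subtracting \eqref{lin} from \eqref{Ul} gives
\[
U_\ell(\sigma)-\int\frac{\rho\,m}{T}\,dr\ge-U_\ell(\rho)+\frac12\int\Big(p\,(j-1)^2+\frac{\rho\,\ell^2(w-1)^2}{r^2}\Big)dr .
\]
Integrate against $8\pi^2\ell\,d\ell\,ds$, and apply Lemma \ref{newton} with $d\nu=8\pi^2\ell\rho\,dr\,d\ell\,ds$. We find $H(\chi)\ge-K(Q)$, with equality for $\chi=\chi_Q$. Conversely, equality forces $w=1$, hence $\sigma=\rho$, for a.e. $(s,\ell)$. It also forces the sections in $u$ to be centered intervals. So $\chi=\chi_Q$.
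\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Item (i) is the case $\chi=\chi_f$ of Proposition \ref{ani}.

For (ii), we use Theorem \ref{burton} with the trivial group. Condition (a) has just been proved. Suppose that $\chi_n\in\mathcal C$ and $H(\chi_n)\to H(Q)$. A subsequence converges weakly-$*$ to some $\chi\in\mathcal C$. The densities are radial, so Lemma \ref{weak} and Proposition \ref{ani} give $\chi=\chi_Q$ and $f_{\chi_n}\to Q$ in $\X$. This is (b).

A spherically symmetric classical solution has the form $f(t)=f(0)\circ\Phi_t^{-1}$. The flow $\Phi_t$ preserves Lebesgue measure and $\ell$, and commutes with rotations. So the follower $g=\min(f(0),Q)\circ\Phi_t^{-1}$ satisfies \eqref{foll}, and (ii) follows.
\end{proof}

\section{Verification of Example \ref{ex}}\label{secex}

Put $\Psi=-\phi$, and write $\rho=g(\Psi)$ for $0<\Psi<\Psi(0)$. We first show that, in all three cases,
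\begin{equation}\label{g3}
g'''\ge0,\qquad g(0+)=g'(0+)=g''(0+)=0 .
\end{equation}
For the Hernquist model, $\Psi=1/(1+r)$ and $4\pi g=2\Psi^4/(1-\Psi)$. For the Jaffe model, $\Psi=\log(1+1/r)$ and $4\pi g=16\sinh^4(\Psi/2)$. Both Taylor series start at order four and have nonnegative coefficients.

For the third model, $\Psi=r^{-1}\log(1+r)$. In terms of $z=1/(1+r)$,
\[
4\pi\rho=\sum_{n\ge3}z^n,\qquad\Psi=\int_0^1\frac{z\,dt}{t+(1-t)z}.
\]
Differentiating under the integral sign gives
\[
\Psi_z\ge\tfrac12,\qquad0\le-z\Psi_{zz}\le2\Psi_z,\qquad z\Psi_{zzz}\le-3\Psi_{zz}.
\]
The first two bounds give the limits in \eqref{g3}. The third shows that, for $n\ge3$,
\[
\frac{d^3z^n}{d\Psi^3}=\frac{nz^{n-3}}{\Psi_z^5}\Big[(n-1)(n-2)\Psi_z^2-3(n-1)z\Psi_z\Psi_{zz}+3z^2\Psi_{zz}^2-z^2\Psi_z\Psi_{zzz}\Big]\ge0 .
\]

By \eqref{g3}, $g(\Psi)=\frac12\int_0^\Psi(\Psi-t)^2g'''(t)\,dt$. Moreover, $\int(a-|v|^2/2)_+^{1/2}dv$ is a positive multiple of $a_+^2$. So, for a suitable $c>0$, the nonincreasing function
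\[
F(e):=c\int_0^{\Psi(0)}(-e-t)_+^{1/2}g'''(t)\,dt
\]
defines a state $Q=F(|v|^2/2+\phi)$ with $\rho_Q=\rho$.

It remains to check that $Q\in\X$. As $\rho$ is decreasing, $\rho(r)\le Cm(r)/r^3$ and $m(r/2)\ge m(r)/8$. In all three cases, $m(r)\le C\min\{r,\log(2+r)\}$. The pressure $\frac13\int|v|^2Q\,dv$ equals $\int_r^\infty\rho\phi'$, so
\[
K(Q)=\frac12\int\frac{\rho\,m}{r}\,dx\le C\int_0^\infty\frac{m^2}{r^2}\,dr<\infty .
\]
Next, $\phi(r)-\phi(r/2)\ge m(r/2)/r$. The monotonicity of $F$ then gives
\[
\rho(r/2)\ge c\,\big(m(r)/r\big)^{3/2}F(\phi(r)).
\]
Hence $Q(x,v)\le F(\phi(r))\le Cm(r)^{-1/2}r^{-3/2}$, and
\[
\iint Q^{9/7}dxdv\le\int\rho\,F(\phi)^{2/7}dx\le C\int_0^\infty\Big(\frac{m^2}{r}\Big)^{3/7}\frac{dr}r<\infty .
\]
Thus each of the three models is an isotropic equilibrium in the sense of Definition \ref{defiso}.

\begin{thebibliography}{99}

\bibitem{Aly} J. J. Aly, On the lowest energy state of a collisionless self-gravitating system under phase space volume constraints, \emph{Mon. Not. R. Astron. Soc.} 241 (1989).

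\bibitem{An} V. A. Antonov, Remarks on the problem of stability in stellar dynamics, \emph{Soviet Astron.} 4 (1961).

\bibitem{BS} C. Bennett and R. Sharpley, \emph{Interpolation of Operators}, Academic Press, 1988.

\bibitem{BT} J. Binney and S. Tremaine, \emph{Galactic Dynamics}, 2nd ed., Princeton University Press, 2008.

\bibitem{BG} A. Burchard and Y. Guo, Compactness via symmetrization, \emph{J. Funct. Anal.} 214 (2004).

\bibitem{Bu} G. R. Burton, Global nonlinear stability for steady ideal fluid flow in bounded planar domains, \emph{Arch. Ration. Mech. Anal.} 176 (2005).

\bibitem{CC} V. Calvez and J. A. Carrillo, Refined asymptotics for the subcritical Keller--Segel system and related functional inequalities, \emph{Proc. Amer. Math. Soc.} 140 (2012).

\bibitem{CCH} V. Calvez, J. A. Carrillo and F. Hoffmann, Uniqueness of stationary states for singular Keller--Segel type models, \emph{Nonlinear Anal.} 205 (2021).

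\bibitem{DFB} J.-P. Doremus, M. R. Feix and G. Baumann, Stability of encounterless spherical stellar systems, \emph{Phys. Rev. Lett.} 26 (1971).

\bibitem{GL} Y. Guo and Z. Lin, Unstable and stable galaxy models, \emph{Comm. Math. Phys.} 279 (2008).

\bibitem{GR01} Y. Guo and G. Rein, Isotropic steady states in galactic dynamics, \emph{Comm. Math. Phys.} 219 (2001).

\bibitem{GR07} Y. Guo and G. Rein, A non-variational approach to nonlinear stability in stellar dynamics applied to the King model, \emph{Comm. Math. Phys.} 271 (2007).

\bibitem{He} L. Hernquist, An analytical model for spherical galaxies and bulges, \emph{Astrophys. J.} 356 (1990).

\bibitem{Ja} W. Jaffe, A simple model for the distribution of light in spherical galaxies, \emph{Mon. Not. R. Astron. Soc.} 202 (1983).

\bibitem{Le} M. Lemou, Extended rearrangement inequalities and applications to some quantitative stability results, \emph{Comm. Math. Phys.} 348 (2016).

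\bibitem{LMR11} M. Lemou, F. M\'ehats and P. Rapha\"el, A new variational approach to the stability of gravitational systems, \emph{Comm. Math. Phys.} 302 (2011).

\bibitem{LMR12} M. Lemou, F. M\'ehats and P. Rapha\"el, Orbital stability of spherical galactic models, \emph{Invent. Math.} 187 (2012).

\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

\bibitem{LP} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system, \emph{Invent. Math.} 105 (1991).

\bibitem{Mc} R. J. McCann, A convexity principle for interacting gases, \emph{Adv. Math.} 128 (1997).

\bibitem{NFW} J. F. Navarro, C. S. Frenk and S. D. M. White, A universal density profile from hierarchical clustering, \emph{Astrophys. J.} 490 (1997).

\bibitem{Pf} K. Pfaffelmoser, Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data, \emph{J. Differential Equations} 95 (1992).

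\bibitem{Re} G. Rein, Reduction and a concentration-compactness principle for energy-Casimir functionals, \emph{SIAM J. Math. Anal.} 33 (2001).

\bibitem{Sc} J. Schaeffer, Steady states in galactic dynamics, \emph{Arch. Ration. Mech. Anal.} 172 (2004).

\bibitem{WWZ} F. Wang, G. Wang and B. Zuo, On the positive constant in Arnold's second stability theorem for a bounded domain, arXiv preprint, May 2025.

\bibitem{WZS} H. Wiechen, H. J. Ziegler and K. Schindler, Relaxation of collisionless self-gravitating matter: the lowest energy state, \emph{Mon. Not. R. Astron. Soc.} 232 (1988).

\bibitem{Wo} G. Wolansky, On nonlinear stability of polytropic galaxies, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 16 (1999).

\end{thebibliography}

\end{document}
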